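# An Efficient Approximation Scheme for Stochastic Load Balancing with Arbitrary Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In stochastic load balancing, jobs with independent random sizes are assigned to machines in advance so as to minimize the expected makespan. For general distributions, the best known guarantee has been a constant factor since the work of Kleinberg, Rabani and Tardos (1997). We give a deterministic efficient polynomial-time approximation scheme (EPTAS) for arbitrary explicitly given distributions and any number of machines. It applies to identical machines, to related machines, and to any fixed number of machine types with arbitrary speeds.

## 1. Introduction

There are $n$ jobs and $m$ machines. Machine $i$ has a speed $s_i>0$ and a type $\kappa(i)\in[K]$. Job $j$ has a nonnegative random size $X_{j\kappa}$ for each type $\kappa$, and different jobs are independent. Each distribution is given as a finite list of rational values and probabilities. We seek a partition $(S_1,\dots,S_m)$ of the jobs that minimizes

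$$\mathbb E\Big[\max_i \sum_{j\in S_i} X_{j\kappa(i)}/s_i\Big].$$

Call the minimum OPT. Related machines are the case $K=1$. Identical machines have $K=1$ and equal speeds.

### Previous results

- Kleinberg, Rabani and Tardos [KRT] introduced the problem and gave an $O(1)$-approximation for identical machines.
- Gupta, Kumar, Nagarajan and Shen [GKNS] gave an $O(1)$-approximation for unrelated machines. This was also the first constant factor for related machines. They showed that evaluating the objective exactly is #P-hard.
- Approximation schemes were known for special distributions on identical machines. Goel and Indyk [GI] gave a PTAS for exponential jobs. De, Khanna, Li and Nikpey [DKLN] gave an EPTAS for Poisson jobs, with running time doubly exponential in $1/\varepsilon$. Ibrahimpur and Swamy [IS] extended the Poisson PTAS to symmetric norms.

See [AGIOS] for a recent account. To our knowledge, the existence of a PTAS was open even for weighted Bernoulli jobs on identical machines.

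### Our result

**Theorem 1.** There is a deterministic algorithm that, given an instance $I$ and $\varepsilon>0$, finds an assignment of expected makespan at most $(1+\varepsilon)\mathrm{OPT}$ in time $f(\varepsilon,K)\cdot|I|^{O(1)}$. The exponent is an absolute constant, and $f(\varepsilon,1)=2^{2^{\mathrm{poly}(1/\varepsilon)}}$.

The deterministic special case is strongly NP-hard, so there is no FPTAS unless P = NP. If $K$ is unbounded, no ratio below $3/2$ is possible unless P = NP [LST].

### Method

Our method has a parallel in the treatment of budgeted uncertainty by Alghouass, Balkanski, Goyal and Megow [ABGM]. There the load of a machine includes its $\Gamma$ largest deviations, so it is not additive over jobs. Following Bertsimas and Sim [BS], they dualize: once a cutoff is fixed, the load is bounded by a sum of effective sizes. Their single global cutoff loses an additive OPT. Bougeret, Jansen, Poss and Rohwedder [BJPR] use machine-dependent cutoffs in their scheme for the robust problem.

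We consider another non-additive quantity, the tail probability of a machine's load. Tails as small as $1/m$ affect the expected maximum, so approximations with constant additive error, as in Li and Yuan [LY], do not suffice. We show that constantly many parameters per machine linearize the tail with *multiplicative* error:

- For each large value, we set aside the $R$ jobs most likely to reach it and use the $R$-th largest probability as a cutoff. The jobs below the cutoff can then be replaced by a Poisson process.
- For small values, we use exponential effective sizes [Hui, KRT], with one dual multiplier per threshold.

We call the resulting linear description a *template*. An additional additive error of $1/N$ requires only $\mathrm{polylog}(N)$ templates.

We then choose a fine and a coarse template for every machine with one mixed integer program. In the spirit of the block packing of [ABGM], we cut its solution into whole machines and regroup the leftovers. The leftovers are so few that coarse templates suffice for them. As a result, only $\mathrm{poly}(\log\log n)$ variables need to be integral. The use of slots and mixed integer programs follows the deterministic schemes [BW, JM].

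We use two standard tools.

- **Mixed integer programming** [Len, Kan]. A program with $d$ integer variables and encoding length $L$ can be solved in time $d^{O(d)}L^{O(1)}$.
- **The Mecke formula** [LP, Ch. 4]. If $\Pi$ is a Poisson process with finite intensity $\nu$ and $F\ge0$, then $\mathbb E\sum_{x\in\Pi}F(x,\Pi\setminus x)=\int\mathbb E F(x,\Pi)\,\nu(dx)$.

## 2. Templates

Assume that $1/\varepsilon\ge100$ is an integer, and write $\log$ for $\log_2$. Set

$$H=1/\varepsilon,\quad B=3/\varepsilon,\quad a=\varepsilon^5,\quad \eta=\varepsilon^8,\quad \gamma=\varepsilon^{20},\quad R=\varepsilon^{-30},\quad \rho=\varepsilon^{40}.$$

Let $V$ be the set of multiples of $\eta$ in $[a-\eta,H-\eta]$, and let $\mathcal S=\{0,\varepsilon,\dots,B\}$. Then $|V|\le\varepsilon^{-9}$, $|\mathcal S|\le4\varepsilon^{-2}$, and every $v\in V$ is at least $a/2$.

Fix an integer *precision* $N\ge4$ and put $\xi=\rho/N$. Let $\mathcal P$ consist of $0$ and the numbers $\xi(1+\rho)^i\le1/a$ for integers $i\ge0$. For $x\in[0,1/a]$, let $\langle x\rangle$ be $x$ rounded down to $\mathcal P$. Thus

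$$\langle x\rangle\le x\le(1+\rho)\langle x\rangle+\xi. \tag{1}$$

For $\mu\in\mathbb R_{\ge0}^V$, let $Z(\mu)=\sum_v v\cdot\mathrm{Poisson}(\mu_v)$. Summands are independent unless a coupling is specified.

### Job data

In Sections 2 and 3, jobs are independent, finitely supported variables $Y_j\in[0,H]$. Define:

- $p_{jv}=\Pr(v+\eta\le Y_j<v+2\eta)$ for $v\in V$. These events partition $\{Y_j\ge a\}$.
- $U_j$, a variable with the law of $Y_j$ conditioned on $Y_j<a$. If that event is null, take $U_j=0$.
- $\beta_j(\lambda)=\lambda^{-1}\ln\mathbb Ee^{\lambda U_j}\in[0,a]$ for $\lambda>0$, and $\beta_j(0)=0$.

A *shape* is a distribution on $\{0,\rho,\dots,H\}$ with $\Pr(D\ge u)\in\mathcal P$ at every positive grid point $u$. The *shape of job $j$* is given by $\Pr(D\ge u)=\langle\Pr(Y_j\ge u)\rangle$. It is stochastically dominated by $Y_j$.

For a set $J$ of jobs, write $L_J=\sum_{j\in J}Y_j$ and $W_J=\sum_{j\in J}U_j$.

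### Definition

A **template** $\tau$ of precision $N$ consists of:

1. a list of $g\le R|V|$ shapes $D_1,\dots,D_g$, called *slots*, whose independent sum $A$ has $\mathbb EA\le1$;
2. a rate $\mu_v\in\mathcal P$ for each $v\in V$;
3. for each $s\in\mathcal S$, a multiple $b_s\in[0,s+2\varepsilon]$ of $\varepsilon$ and a multiple $\lambda_s\in[0,\Lambda]$ of $\varepsilon/(2B)$, where $\Lambda=\lceil\log(1/\xi)\rceil/\varepsilon$.

A template has $\mathrm{poly}(1/\varepsilon)$ entries, each with at most $\mathrm{poly}(1/\varepsilon)\log N$ possible values. Hence there are at most $(\log N)^C$ templates, for an integer $C=\mathrm{poly}(1/\varepsilon)$.

Let $\pi_v$ be the $R$-th largest of the numbers $\Pr(D_h\ge v+\eta)$, or $0$ if $g<R$. The **cutoff** for $v$ is

$$\theta_v=2\pi_v+\xi .$$

Since $Ra\pi_v\le\mathbb EA\le1$, we have $\pi_v\le\varepsilon^{25}$ and $\xi\le\theta_v\le\gamma$.

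Job $j$ is *light* for $\tau$ if $\Pr(Y_j\ge v+\eta)\le\theta_v$ for all $v\in V$. A light job has $p_{jv}\le\theta_v$ and $\Pr(Y_j\ge a)\le\gamma$.

A set $S$ **fits** $\tau$ if $S=G\sqcup J$, where the jobs of $G$ occupy distinct slots of their own shapes, the jobs of $J$ are light, and

$$\sum_{j\in J}p_{jv}\le(1+\rho)\mu_v+\xi\quad(v\in V),\qquad \sum_{j\in J}\beta_j(\lambda_s)\le b_s\quad(s\in\mathcal S). \tag{2}$$

It **nearly fits** $\tau$ if the same holds with the right-hand sides increased by $4|V|\theta_v$ and by $\varepsilon$, respectively.

### The load predicted by a template

Put $\chi_s=\exp(\lambda_s(b_s-s-3\varepsilon))\le1$. Let $W_\tau$ take values in $\mathcal S\cup\{B+\varepsilon\}$, with

$$\Pr(W_\tau>s)=\min_{s'\in\mathcal S,\ s'\le s}\chi_{s'}\qquad(s\in\mathcal S).$$

Define

$$L_\tau=A+Z(\mu)+W_\tau,\qquad w_\tau(t)=\frac{\big(\Pr(L_\tau>t+2\varepsilon)-1/N\big)_+}{1+5\varepsilon}.$$

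**Theorem 2.**

(a) Every set $S$ with $\mathbb EL_S\le1$ fits a template $\tau$ such that $w_\tau(t)\le\Pr(L_S>t)$ for all $t\in[0,2H]$.

(b) If $S$ nearly fits $\tau$, then $\Pr(L_S>t+8\varepsilon)\le(1+10\varepsilon)w_\tau(t)+3/N$ for all $t\in[0,2H]$.

## 3. Proof of Theorem 2

### 3.1 The cutoff inequality

The first lemma says that an extra jump of size $v$ and probability $\theta_v$ has little relative effect on the tail. The reason is that any of $R$ slots could have supplied that jump.

**Lemma 3.** For every template, every $v\in V$, every real $t\le B$, and every $Q\ge0$ independent of $A$,

$$\theta_v\Pr(A+Q+v>t)\le\gamma\Pr(A+Q>t)+\xi .$$

*Proof.* By conditioning on $Q$, we may assume $Q=0$. The claim is trivial if $\pi_v=0$. Otherwise take $R$ slots $h$ with $\Pr(D_h\ge v+\eta)\ge\pi_v$. For each of them, independence gives

$$\begin{aligned}\Pr(D_h\ge v+\eta,\ A-D_h\le B,\ A>t)&\ge\pi_v\Pr(t-v-\eta<A-D_h\le B)\\&\ge\pi_v\Pr(t-v<A\le t,\ D_h\le\eta).\end{aligned}$$

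In any outcome, at most $1+B/\eta$ slots satisfy both $D_h\ge\eta$ and $A-D_h\le B$. If $A\le t$, then at least $R-B/\eta$ of the chosen slots have $D_h\le\eta$. Summing over $h$ therefore gives

$$\pi_v\Pr(t-v<A\le t)\le\frac{1+B/\eta}{R-B/\eta}\Pr(A>t)\le4\varepsilon^{21}\Pr(A>t).$$

Hence $\pi_v\Pr(A+v>t)\le(4\varepsilon^{21}+\varepsilon^{25})\Pr(A>t)\le\frac\gamma2\Pr(A>t)$. Now use $\theta_v=2\pi_v+\xi$. ∎

### 3.2 Poisson approximation with relative error

**Lemma 4.** Let $J$ be a set of light jobs, let $p_v=\sum_{j\in J}p_{jv}$, and let $0\le t\le B-\varepsilon$. Then

(i) $(1-\varepsilon)\Pr(A+W_J+Z(p)>t+\varepsilon)\le\Pr(A+L_J>t)+\varepsilon^{-16}\xi$;

(ii) $\Pr(A+L_J>t+\varepsilon)\le\Pr\big(A+W_J+Z(p/(1-\gamma))>t\big)$.

*Proof.* (i) Give each $j\in J$ an independent Poisson process $\Pi_j$ on the time interval $[0,1]$, in which points with mark $v$ arrive at rate $p_{jv}$. Let $\tilde Y_j$ be the mark of the first point, or $U_j$ if there is no point.

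The first point exists and has mark $v$ with probability at most $p_{jv}$. On an event of probability $p_{jv}$, the variable $Y_j$ is at least $v+\eta$, which exceeds both $v$ and $U_j$. Off these events, $Y_j$ has the law of $U_j$. So $Y_j$ stochastically dominates $\tilde Y_j$.

Let $\tilde L=A+\sum_j\tilde Y_j$, and let $L'$ be $A+W_J$ plus the sum of all marks. Then $L'$ has the law of $A+W_J+Z(p)$. With $E=\{\tilde L\le t,\ L'>t+\varepsilon\}$, we get

$$\Pr(L'>t+\varepsilon)\le\Pr(A+L_J>t)+\Pr(E).$$

To bound $\Pr(E)$, let a superscript $-x$ denote evaluation after deleting the point $x$, and put

$$\Xi=\mathbf 1[L'>t+\varepsilon]\sum_j\sum_{x\in\Pi_j}\tilde Y_j^{-x}\,\mathbf 1[\tilde L^{-x}\le B].$$

We claim that $\Xi\ge a/2$ on $E$.

- Suppose some $\Pi_j$ has at least two points. Deleting its last point changes neither $\tilde L$ nor $\tilde Y_j\ge a/2$. That point contributes at least $a/2$.
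- Otherwise $\sum_{j:\Pi_j\ne\emptyset}U_j=L'-\tilde L>\varepsilon$. Deleting the only point of $\Pi_j$ turns $\tilde Y_j$ into $U_j$ and leaves $\tilde L\le t+a\le B$. So $\Xi>\varepsilon$.

By the Mecke formula, the bound $p_{jv}\le\theta_v$, and Lemma 3,

$$\begin{aligned}\mathbb E\,\Xi&=\sum_{j,v}p_{jv}\,\mathbb E\big[\tilde Y_j\mathbf 1[\tilde L\le B]\,\mathbf 1[L'+v>t+\varepsilon]\big]\\&\le B\sum_v\theta_v\Pr(L'+v>t+\varepsilon)\ \le\ B|V|\big(\gamma\Pr(L'>t+\varepsilon)+\xi\big).\end{aligned}$$

Since $2B|V|/a\le6\varepsilon^{-15}$, it follows that $\Pr(E)\le\varepsilon\Pr(L'>t+\varepsilon)+\varepsilon^{-16}\xi$. This proves (i).

(ii) Let $\alpha_j=\Pr(Y_j\ge a)\le\gamma$. This time give $\Pi_j$ the rates

$$p_{jv}\cdot\frac{-\ln(1-\alpha_j)}{\alpha_j}\le\frac{p_{jv}}{1-\gamma},$$

or zero rates if $\alpha_j=0$. Now the first point exists and has mark $v$ with probability exactly $p_{jv}$. We can therefore couple so that $Y_j=U_j$ when there is no point, and $Y_j\le v+2\eta\le(1+4\eta/a)v$ when the first mark is $v$.

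Under this coupling, $A+L_J$ is at most $1+4\eta/a$ times the sum of $A$, $W_J$ and all marks. Since $4\eta B/a\le\varepsilon$, part (ii) follows. ∎

**Lemma 5.** Suppose $\nu_v\le(1+3\gamma)(\mu_v+5|V|\theta_v)$ for all $v$. For every independent $Q\ge0$ and every $t\le B$,

$$\Pr(A+Q+Z(\nu)>t)\le\frac{e^\varepsilon}{1-\varepsilon}\Big(\Pr(A+Q+Z(\mu)>t)+\frac\varepsilon N\Big).$$

*Proof.* Put $\mu'_v=\mu_v+5|V|\theta_v$ and $L'=A+Q+Z(\mu')$. By monotonicity we may assume $\nu=(1+3\gamma)\mu'$.

We obtain $Z(\mu')$ from $Z(\nu)$ by keeping each Poisson point with probability $1/(1+3\gamma)$. If $A+Q+Z(\nu)>t$, then some set of at most $r=2B/a+1$ points already brings the total above $t$. All of them are kept with probability at least $(1+3\gamma)^{-r}\ge e^{-\varepsilon}$. So the left-hand side is at most $e^\varepsilon\Pr(L'>t)$.

Next write $L'=A+Q+Z(\mu)+\sum_v vP_v$, where $P_v$ is Poisson with mean $5|V|\theta_v$. By the Mecke formula and Lemma 3,

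$$\begin{aligned}\Pr(L'>t)-\Pr(A+Q+Z(\mu)>t)&\le\sum_v\mathbb E\big[P_v\mathbf 1[L'>t]\big]\\&=\sum_v5|V|\theta_v\Pr(L'+v>t)\\&\le5|V|^2\big(\gamma\Pr(L'>t)+\xi\big).\end{aligned}$$

The last expression is at most $\varepsilon\Pr(L'>t)+\varepsilon/N$. Rearranging proves the lemma. ∎

### 3.3 Duality for small values

The next lemma is Cramér's change of measure. For small summands, the Chernoff bound is tight up to a shift of the threshold.

**Lemma 6.** Let $W=W_J$ and $s\in\mathcal S$. There is a multiple $\lambda\in[0,\Lambda]$ of $\varepsilon/(2B)$ such that

$$\mathbb Ee^{\lambda(W-s-2\varepsilon)}\le\min\{1,\ (1+3\varepsilon)\Pr(W>s)+2\xi\}.$$

*Proof.* Let $\psi(\lambda)=\ln\mathbb Ee^{\lambda W}$. Under the measure with density $e^{\lambda W-\psi(\lambda)}$, the $U_j\in[0,a]$ remain independent. So under this measure $W$ has mean $\psi'(\lambda)$ and variance at most $a\psi'(\lambda)$. Note also that $a(s+\varepsilon)/\varepsilon^2\le\varepsilon$.

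We first find a real $\lambda\in[0,\Lambda]$ with

$$e^{\psi(\lambda)-\lambda(s+2\varepsilon)}\le\frac{\Pr(W>s)}{1-\varepsilon}+\xi .$$

- If $\psi'(0)\ge s+\varepsilon$, Chebyshev's inequality gives $\Pr(W\le s)\le a\psi'(0)/(\psi'(0)-s)^2\le\varepsilon$. Take $\lambda=0$.
- If $\psi'(\Lambda)\le s+\varepsilon$, convexity gives $\psi(\Lambda)\le\Lambda(s+\varepsilon)$. Take $\lambda=\Lambda$ and use $e^{-\varepsilon\Lambda}\le\xi$.
- Otherwise choose $\lambda$ with $\psi'(\lambda)=s+\varepsilon$. By Chebyshev's inequality, the event $s<W<s+2\varepsilon$ has tilted probability at least $1-\varepsilon$. Hence $\Pr(W>s)\ge(1-\varepsilon)e^{\psi(\lambda)-\lambda(s+2\varepsilon)}$.

Round $\lambda$ down to a multiple of $\varepsilon/(2B)$. Since $W\ge0$ and $s+2\varepsilon\le2B$, the expectation grows by a factor of at most $e^\varepsilon$. If it now exceeds $1$, use $\lambda=0$ instead. ∎

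### 3.4 Proof of Theorem 2(a)

For each $v$, select the $R$ jobs of $S$ with the largest values of $\Pr(Y_j\ge v+\eta)$, or all of $S$ if $|S|\le R$. Let $G$ be the set of all selected jobs, and use their shapes as the slots. Then $g\le R|V|$ and $\mathbb EA\le1$.

Let $J=S\setminus G$. Every $j\in J$ has $\langle\Pr(Y_j\ge v+\eta)\rangle\le\pi_v$, so $j$ is light by (1). The sums $p_v=\sum_{j\in J}p_{jv}$ are at most $1/a$, because $\mathbb EL_S\le1$. Put $\mu_v=\langle p_v\rangle$.

Take $\lambda_s$ from Lemma 6. Then $\sum_{j\in J}\beta_j(\lambda_s)\le s+2\varepsilon$. Let $b_s$ be this sum rounded up to a multiple of $\varepsilon$. The set $S$ fits the resulting template, and

$$\chi_s\le\mathbb Ee^{\lambda_s(W_J-s-2\varepsilon)}\le(1+3\varepsilon)\Pr(W_J>s)+2\xi .$$

Consequently, for every real $x$,

$$\Pr(W_\tau>x+\varepsilon)\le(1+3\varepsilon)\Pr(W_J>x)+2\xi .$$

For $x\in[0,B]$ this follows by rounding $x$ up to $\mathcal S$, and for other $x$ it is trivial.

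Condition on $A+Z(\mu)$ and apply this inequality. Then use $\mu\le p$, Lemma 4(i), and the fact that $L_G$ dominates $A$:

$$\begin{aligned}\Pr(L_\tau>t+2\varepsilon)&\le(1+3\varepsilon)\Pr(A+W_J+Z(p)>t+\varepsilon)+2\xi\\&\le\frac{1+3\varepsilon}{1-\varepsilon}\big(\Pr(L_S>t)+\varepsilon^{-16}\xi\big)+2\xi\\&\le(1+5\varepsilon)\Pr(L_S>t)+1/N .\end{aligned}$$

Thus $w_\tau(t)\le\Pr(L_S>t)$. ∎

### 3.5 Proof of Theorem 2(b)

Let $S=G\sqcup J$ nearly fit $\tau$. Round the values of the jobs in $G$ down to multiples of $\rho$. This reduces the load by at most $g\rho\le\varepsilon$.

Then replace these jobs by their shapes, one at a time. Conditioning on all other jobs and using (1), each replacement costs a factor $1+\rho$ and an additive $\xi$ in the tail probability. Adding the unoccupied slots only increases the load. Since $(1+\rho)^g\le e^\varepsilon$ and $g\xi\le\varepsilon/N$,

$$\Pr(L_S>t+8\varepsilon)\le e^\varepsilon\big(\Pr(A+L_J>t+7\varepsilon)+\varepsilon/N\big). \tag{3}$$

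The sums $p_v=\sum_{j\in J}p_{jv}$ satisfy

$$\frac{p_v}{1-\gamma}\le\frac{(1+\rho)\mu_v+\xi+4|V|\theta_v}{1-\gamma}\le(1+3\gamma)(\mu_v+5|V|\theta_v).$$

So Lemmas 4(ii) and 5 give

$$\Pr(A+L_J>t+7\varepsilon)\le\frac{e^\varepsilon}{1-\varepsilon}\big(\Pr(A+Z(\mu)+W_J>t+6\varepsilon)+\varepsilon/N\big). \tag{4}$$

Since $\sum_{j\in J}\beta_j(\lambda_s)\le b_s+\varepsilon$, the Chernoff bound gives $\Pr(W_J>s+4\varepsilon)\le\chi_s$ for each $s\in\mathcal S$. Hence $\Pr(W_J>x+4\varepsilon)\le\Pr(W_\tau>x)$ for all real $x\le B$. Conditioning on $A+Z(\mu)$ yields

$$\Pr(A+Z(\mu)+W_J>t+6\varepsilon)\le\Pr(L_\tau>t+2\varepsilon). \tag{5}$$

Combining (3), (4) and (5),

$$\Pr(L_S>t+8\varepsilon)\le(1+4\varepsilon)\Pr(L_\tau>t+2\varepsilon)+1/N\le(1+10\varepsilon)w_\tau(t)+3/N. \qquad∎$$

## 4. Truncation and rounding

Fix an assignment of a set of jobs, and let $X_j$ be the processing time of job $j$ on its machine. Let $M$ be the makespan. Let $M'$ be the *truncated makespan*, computed with the times $\min(X_j,H)$.

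**Lemma 7.**

(a) If $\mathbb EM\le1$, then $\mathbb EM'+\sum_j\mathbb E(X_j-H)_+\le1+2\varepsilon$.

(b) If $u=\mathbb E\min(M',2H)\le1.4$, then $\mathbb EM'\le u+2\varepsilon$.

*Proof.* (a) Let $M_{-j}$ be the makespan without job $j$. It is independent of $X_j$, and $\Pr(M_{-j}\le H)\ge1-\varepsilon$ by Markov's inequality. The events $\{X_j>H,\ M_{-j}\le H\}$ are disjoint, and on the $j$-th of them $M-M'=X_j-H$. Since $M\ge M'$ always,

$$1\ge\mathbb EM'+(1-\varepsilon)\sum_j\mathbb E(X_j-H)_+ .$$

Divide by $1-\varepsilon$.

(b) Reveal the jobs one at a time, and stop when the truncated makespan of the revealed jobs first exceeds $H$. At that moment it is at most $2H$. The remaining jobs add at most their own truncated makespan, whose conditional mean is at most $\mathbb EM'$. Thus

$$\mathbb E(M'-2H)_+\le\Pr(M'>H)\,\mathbb EM'\le\varepsilon u\,\mathbb EM'.$$

It follows that $\mathbb EM'\le u/(1-\varepsilon u)\le u+2\varepsilon$. ∎

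The next lemma is a standard iterated rounding in the style of Beck and Fiala [BF].

**Lemma 8.** Consider variables $x_e\ge0$, a linear cost, and three kinds of rows:

- *Job rows* $\sum x_e=1$. Each variable lies in exactly one.
- *Slot rows* $\sum x_e\le1$. Each variable lies in at most one.
- *Soft rows* $\sum_e a_{re}x_e\le b_r$, where $a_{re}\ge0$ and $\sum_ra_{re}\le2$. They involve only variables that lie in no slot row.

Given a feasible point, one can find in polynomial time a $0/1$ point of no greater cost that satisfies all job and slot rows and violates each soft row by at most $4$.

*Proof.* Repeat the following. Compute a minimum-cost vertex of the system in the unfixed variables. Fix all variables equal to $0$ or $1$. Delete every soft row whose coefficients on unfixed variables sum to at most $4$. The cost never increases, and a deleted row ends up violated by at most $4$.

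Suppose that unfixed variables remain and an iteration makes no progress. Let each unfixed variable give $1/2$ token to its job row, $1/2$ to its slot row if it has one, and $a_{re}/4$ to each soft row $r$. Each variable gives at most one token in total.

A tight job or slot row that contains an unfixed variable contains at least two, so it receives at least one token. Each remaining soft row receives more than one token. If a soft row remains, there are therefore fewer tight rows than variables, which is impossible at a vertex. If none remains, the system is a bipartite matching system and its vertices are integral. This is again a contradiction. ∎

## 5. The algorithm

### 5.1 Preprocessing

Within each type, round every speed down to $(1+\varepsilon)^{-\ell}$ times the largest speed of that type, for an integer $\ell\ge0$. This increases OPT by a factor of at most $1+\varepsilon$, and undoing the rounding can only improve an assignment.

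The machines now form *classes* $c=(\kappa,\ell)$, and we consider only nonempty classes. Let $m_c$ be the number of machines in class $c$, and let $X_{jc}$ be the processing time of job $j$ on them.

We give a procedure with the following guarantee.

> (∗) It either fails or returns an assignment of expected makespan at most $1+43\varepsilon$. It does not fail if $\mathrm{OPT}\le1$.

This suffices. With $\omega=\max_j\min_c\mathbb EX_{jc}$, we have $\omega\le\mathrm{OPT}\le n\omega$, and the case $\omega=0$ is trivial. Run the procedure with time unit $\omega(1+\varepsilon)^i$ for $i=0,1,\dots$, and return the first success. The ratio is at most $(1+\varepsilon)^2(1+43\varepsilon)\le1+50\varepsilon$. Finally, rescale $\varepsilon$.

Put $Y_{jc}=\min(X_{jc},H)$ and $e_{jc}=\mathbb E(X_{jc}-H)_+$. In class $c$, we apply the notions of Section 2 to the jobs $Y_{jc}$.

### 5.2 Two precisions

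*Fine* templates have precision $N_1=n/\varepsilon^2$. Let $T_1\le(\log N_1)^C$ be their number. Let $k\ge2$ be the least integer with

$$2^k\ge Kk^{C+1}T_1/\varepsilon^3. \tag{6}$$

*Coarse* templates have precision $N_0=2^k$. Their number is $T_0\le k^C$.

Call a class $(\kappa,\ell)$ *fast* if $\ell<k/\varepsilon$, and *slow* otherwise. The number $d$ of pairs consisting of a fast class and a coarse template satisfies

$$d\le Kk^{C+1}/\varepsilon,\qquad dT_1\le\varepsilon^2N_0. \tag{7}$$

### 5.3 The mixed integer program

Let $P(c,\tau)$ be the polytope of vectors $z\in[0,1]^n$ that *fractionally fit* $\tau$ in class $c$. This means that $z_j=z_j^0+\sum_{h=1}^g z_j^h$ with nonnegative parts, such that:

- for each slot $h$, we have $\sum_jz_j^h\le1$, and $z_j^h=0$ unless job $j$ has the shape of that slot;
- $z_j^0=0$ unless job $j$ is light;
- the inequalities (2) hold when each job $j$ is weighted by $z_j^0$.

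For $y\ge0$, the condition $z\in yP(c,\tau)$ is a linear system in $y$, $z$ and the auxiliary parts.

Let $\mathcal T=\{0,\varepsilon,\dots,2H-\varepsilon\}$, so that $|\mathcal T|=2/\varepsilon^2$. Put $\phi_\tau(t)=-\ln(1-w_\tau(t))$.

We enumerate all vectors $q\in\{0,\varepsilon^2,\dots,1\}^{\mathcal T}$, and write $\bar q=\varepsilon\sum_tq_t$. For each $q$ we solve the program below. For every class $c$, coarse template $\sigma$ and fine template $\tau$, it has a scalar $y_{c\sigma\tau}\ge0$ and a vector $z^{c\sigma\tau}\in\mathbb R^n$.

$$z^{c\sigma\tau}\in y_{c\sigma\tau}P(c,\sigma),\qquad z^{c\sigma\tau}\in y_{c\sigma\tau}P(c,\tau) \tag{M1}$$

$$\sum_jz_j^{c\sigma\tau}\,\mathbb EX_{jc}\le y_{c\sigma\tau} \tag{M2}$$

$$\sum_{c,\sigma,\tau}z_j^{c\sigma\tau}=1\ \text{ for all } j,\qquad\sum_{\sigma,\tau}y_{c\sigma\tau}=m_c\ \text{ for all } c \tag{M3}$$

$$\sum_{c,\sigma,\tau}y_{c\sigma\tau}\max\{\phi_\sigma(t),\phi_\tau(t)\}\le-\ln(1-q_t)\quad\text{for all } t\in\mathcal T \text{ with } q_t<1 \tag{M4}$$

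$$\bar q+\sum_{c,\sigma,\tau,j}e_{jc}z_j^{c\sigma\tau}\le1+5\varepsilon \tag{M5}$$

$$\sum_\tau y_{c\sigma\tau}\in\mathbb Z\quad\text{for all fast } c \text{ and all }\sigma \tag{M6}$$

The program has $d$ integer variables. The procedure fails if the program is infeasible for every $q$.

**Numerical precision.** We replace the irrational data by nonnegative rationals, always in the direction that relaxes the program.

- Round each $\beta_j(\lambda_s)$ down by at most $\varepsilon/(2n)$.
- Round each $\phi_\tau(t)$ down by at most $\varepsilon^2/(2m)$.
- Round each $-\ln(1-q_t)$ up by at most $\varepsilon^2/2$.

A feasible solution then satisfies the exact form of (M4) up to an additive $\varepsilon^2$. These approximations take polynomial time. Indeed, $L_\tau$ is supported on multiples of $\rho$, so its law on $[0,B]$ is a convolution on $B/\rho+1$ points. Moreover $w_\tau(t)\le1/(1+5\varepsilon)$ is bounded away from $1$.

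**Lemma 9.** If $\mathrm{OPT}\le1$, the program is feasible for some $q$.

*Proof.* In an optimal assignment, every machine has expected load at most $1$. Theorem 2(a) gives each machine a coarse template $\sigma$ and a fine template $\tau$. Let $y_{c\sigma\tau}$ count the class-$c$ machines with this pair, and let $z^{c\sigma\tau}$ be the indicator vector of their jobs. Then (M1), (M2), (M3) and (M6) hold.

Let $q_t$ be $\Pr(M'>t)$ rounded up to a multiple of $\varepsilon^2$. A machine with truncated load $L_i$ contributes at most $-\ln\Pr(L_i\le t)$ to (M4). By independence, these bounds sum to $-\ln\Pr(M'\le t)\le-\ln(1-q_t)$. So (M4) holds.

Finally,

$$\bar q\le\varepsilon\sum_{t\in\mathcal T}\Pr(M'>t)+2\varepsilon\le\mathbb EM'+3\varepsilon,$$

and Lemma 7(a) gives (M5). ∎

### 5.4 From a feasible solution to an assignment

**Step 1: cut into machines.** For each triple with $y=y_{c\sigma\tau}>0$, put $\zeta^{c\sigma\tau}=z^{c\sigma\tau}/y$. Create $\lfloor y\rfloor$ *fine machines* of class $c$, each with template $\tau$ and fractional job vector $\zeta^{c\sigma\tau}$. A leftover of weight $r_{c\sigma\tau}=y-\lfloor y\rfloor<1$ remains.

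**Step 2: regroup the fast leftovers.** Fix a fast class $c$ and a coarse template $\sigma$. By (M6), $r=\sum_\tau r_{c\sigma\tau}$ is an integer, and $r\le T_1$. If $r>0$, create $r$ *coarse machines* of class $c$, each with template $\sigma$ and job vector

$$\frac1r\sum_\tau r_{c\sigma\tau}\,\zeta^{c\sigma\tau}.$$

This vector lies in $P(c,\sigma)$ by convexity. We have used at most $m_c$ machines in each class. By (7), at most $\varepsilon^2N_0$ machines are coarse.

**Step 3: spill the slow leftovers.** Send the leftover job fractions of each slow class $(\kappa,\ell)$ to a fastest machine of type $\kappa$. They are kept outside that machine's template and are charged their full expected processing time.

By (M2), each leftover is charged at most $(1+\varepsilon)^{-\ell}$. Using $(1+\varepsilon)^{1/\varepsilon}\ge2$ and (6), the total charge is at most

$$KT_0T_1\sum_{\ell\ge k/\varepsilon}(1+\varepsilon)^{-\ell}\le KT_0T_1\cdot\frac{2^{1-k}}{\varepsilon}\le\varepsilon .$$

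**Step 4: round.** Each job is now split among three kinds of options: a slot of a machine, the light part of a machine, or a spill to some type $\kappa$. In class $c$, the first two options cost $e_{jc}$. A spill costs $\mathbb EX_{j,(\kappa,0)}$. By (M5) and Step 3, the total fractional cost is at most $1+6\varepsilon-\bar q$.

Take the inequalities (2) of every machine as soft rows. Divide the row for $v$ by $|V|\theta_v$, and divide the row for $s$ by $|\mathcal S|a$. Light jobs have $p_{jv}\le\theta_v$ and $\beta_j\le a$, so every column sums to at most $2$.

Apply Lemma 8. In the original scale, the row for $v$ is violated by at most $4|V|\theta_v$. The row for $s$ is violated by at most $4|\mathcal S|a+\varepsilon/2\le\varepsilon$, including the numerical error. Hence the unspilled jobs on every machine nearly fit its template.

**Lemma 10.** The resulting assignment has expected makespan at most $1+43\varepsilon$.

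*Proof.* Let $M$ be its makespan, and let $M'$ be the truncated makespan of the unspilled jobs. Pointwise, $M$ is at most $M'$ plus the total excess over $H$ of the unspilled jobs plus the total processing time of the spilled jobs. The expectation of the last two terms is the cost in Step 4. So

$$\mathbb EM\le\mathbb EM'+1+6\varepsilon-\bar q. \tag{8}$$

For a vector $w$ with entries in $[0,1]$, let $\Phi(w)=1-\prod_i(1-w_i)$. This is the probability of a union of independent events. It is monotone and 1-Lipschitz in each coordinate. Also $\Phi(w/b)\ge\Phi(w)/b$ for $b\ge1$, as one sees by keeping each event independently with probability $1/b$. Therefore independent events with probabilities at most $bw_i+\delta_i$ have a union of probability at most $b\Phi(w)+\sum_i\delta_i$.

Fix $t\in\mathcal T$, and let $w_i$ be the value at $t$ of the function $w_\tau$ for the template of machine $i$. Constraint (M4) charges each unit of $y$ for the larger of its two templates' values. Hence, when $q_t<1$,

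$$\sum_i-\ln(1-w_i)\le-\ln(1-q_t)+\varepsilon^2 .$$

So $\Phi(w)\le q_t+\varepsilon^2$. This bound is trivial when $q_t=1$.

Apply Theorem 2(b) to the nonempty machines. At most $n$ of them are fine and at most $\varepsilon^2N_0$ are coarse. Their additive errors sum to at most $3n/N_1+3\varepsilon^2=6\varepsilon^2$. Thus

$$\Pr(M'>t+8\varepsilon)\le(1+10\varepsilon)(q_t+\varepsilon^2)+6\varepsilon^2\le(1+10\varepsilon)q_t+8\varepsilon^2 .$$

Since $\bar q\le1+5\varepsilon$,

$$\mathbb E\min(M',2H)\le8\varepsilon+\varepsilon\sum_{t\in\mathcal T}\Pr(M'>t+8\varepsilon)\le(1+10\varepsilon)\bar q+24\varepsilon\le\bar q+35\varepsilon\le1.4 .$$

Lemma 7(b) gives $\mathbb EM'\le\bar q+37\varepsilon$. Substituting into (8) completes the proof. ∎

Lemmas 9 and 10 establish (∗).

### 5.5 Running time

Let $x=\log\log(4n)\ge1$. Then $\log T_1\le\mathrm{poly}(1/\varepsilon)\,x$. The minimality of $k$ in (6) gives

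$$k=O\big(\log(KT_1/\varepsilon)+C\log C\big)\le\mathrm{poly}(1/\varepsilon)\log(2K)\,x .$$

Below, $f_1,f_2,f_3$ depend only on $\varepsilon$ and $K$, and each is $2^{\mathrm{poly}(1/\varepsilon)}$ when $K=1$. We use the elementary inequality

$$b\,y^r\le b(3r)^r2^{y/2}\le2^y+b^2(3r)^{2r}\qquad(b,y\ge0,\ r\ge1). \tag{9}$$

By (7), $d\le f_1x^{C+1}$. Applying (9) with $y=x$ gives

$$d^{O(d)}\le2^{O(d^2)}\le2^{2^x+f_2}=4n\cdot2^{f_2}.$$

Applying (9) with $y=\log(4n)$ gives $T_0T_1\le f_3n$. So each program has encoding length $(f_3|I|)^{O(1)}$.

There are $O(\varepsilon^{-1}\log(2n))$ time units to try and $2^{\mathrm{poly}(1/\varepsilon)}$ vectors $q$. All other steps take time polynomial in the size of the program and of its solution. The total time is $f(\varepsilon,K)|I|^{O(1)}$, with $f(\varepsilon,1)=2^{2^{\mathrm{poly}(1/\varepsilon)}}$. This proves Theorem 1. ∎
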